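\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bq}{\mathbf q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}

\begin{document}

\title[Small maximum local time and the Edwards measure]{Simple random walk conditioned on a small maximum local time and the Edwards polymer measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the scaling limit of simple random walk on $\Z^d$, $d\ge3$, conditioned to visit no site more than $k$ times in $n$ steps. In dimension three we find a transition at half the typical value $\alpha\log n$ of the maximum local time. If $k-\frac\alpha2\log n-\alpha\log\log n$ tends to infinity, the limit is Brownian motion. If it converges, the limit is Westwater's Edwards polymer measure with an explicit coupling constant, and is therefore singular with respect to Wiener measure. The limit is Brownian for $k\ge4\alpha\log\log n$ when $d=4$, and for every sufficiently large fixed $k$ when $d\ge5$. The proof rests on a characterization of the polymer measure by a gluing identity.
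\end{abstract}

\maketitle

\section{Introduction}

What does a random walk look like when it is forced to spread its visits more evenly than usual? Let $(S_n)_{n\ge0}$ be simple random walk on $\Z^d$, $d\ge3$, started at the origin, and set
\[
\xi^*(n):=\max_{x\in\Z^d}\#\{0\le i\le n:S_i=x\},\qquad
\gamma:=\PP(S_i\ne0\text{ for all }i\ge1).
\]
We write $r:=1-\gamma$ and $\alpha:=-1/\log r$. Erd\H os and Taylor \cite{ET} proved that $\xi^*(n)\sim\alpha\log n$ almost surely. The cost of a downward deviation was found by Li and Zheng \cite{LZ1,LZ2}: for $\beta\in(0,1]$, $u\in\R$ and $k=\lfloor\beta\alpha\log n+u\rfloor$,
\begin{equation}\label{eq:LZ}
\PP(\xi^*(n)\le k)=\exp\{-(1+o(1))\,\gamma\,n\,r^k\}.
\end{equation}

Formula \eqref{eq:LZ} has the same form for all $\beta$ and all $d\ge3$. It is what one would obtain if heavily visited sites were independent local accidents, and it suggests that removing them leaves the shape of the trajectory unchanged. On the other hand, for $k=1$ the conditioned walk is the self-avoiding walk, and on the line a bound on the local times makes the motion ballistic \cite{BB}.

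In this paper we study the conditioned trajectory itself. For $d\ge4$ it is Brownian throughout the range of \eqref{eq:LZ}. For $d=3$ it is Brownian when $\beta>1/2$, but near $\beta=1/2$ it converges to a self-repelling continuum polymer. This transition is invisible in \eqref{eq:LZ}.

\subsection{Main results}

Let $S^{(n)}_t:=\sqrt{d/n}\,S_{nt}$, $0\le t\le1$, with linear interpolation. Convergence in law refers to the uniform topology. The parameter that governs the conditioned walk is
\[
g_k:=\gamma^3\,k\,r^{k-1}.
\]

We recall the three-dimensional Edwards measure. Let $\nu_0$ be Wiener measure on $C([0,1],\R^3)$, and let $\varphi_t$ be the centered Gaussian density on $\R^3$ with covariance $t\,\mathrm{Id}$. For $\lambda\ge0$ and $h>0$, define the probability measure
\begin{equation}\label{eq:nu}
\nu_{\lambda,h}(d\omega)\ \propto\ \exp\Big\{-\lambda\iint_{0\le u,\ u+h\le v\le1}\delta(\omega_v-\omega_u)\,du\,dv\Big\}\,\nu_0(d\omega).
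\end{equation}
The integral is defined by replacing $\delta$ with $\varphi_\eps$ and letting $\eps\to0$. As $h\to0$, the measures $\nu_{\lambda,h}$ converge weakly to a measure $\nu_\lambda$; see Bolthausen \cite{Bol} for small $\lambda$ and Albeverio and Zhou \cite{AZ} for all $\lambda$. By \cite{AZ}, this is the polymer measure first constructed by Westwater \cite{W1,W2}. For $\lambda>0$ it is singular with respect to $\nu_0$ \cite{W2}.

\begin{theorem}\label{thm:three}
Let $d=3$. Consider a sequence of pairs $(n,k)$ of positive integers such that $n\to\infty$ and
\[
\sqrt{27\,n}\;g_k\longrightarrow\lambda\in[0,\infty).
\]
Then the law of $S^{(n)}$ under $\PP(\,\cdot\mid\xi^*(n)\le k)$ converges weakly to $\nu_\lambda$.
\end{theorem}

To put this on the scale of \eqref{eq:LZ}, write
\[
k=\frac\alpha2\log n+\alpha\log\log n+u_n .
\]
If $u_n\to+\infty$, the limit is standard Brownian motion. If $u_n\to u\in\R$, the limit is $\nu_\lambda$ with
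\[
\lambda=\frac{3\sqrt3}{2}\,\alpha\,\gamma^3(1-\gamma)^{u-1}.
\]
Since $k$ is an integer, the second case concerns subsequences of $n$. Every $\lambda>0$ is attained.

\begin{theorem}\label{thm:high}
Consider a sequence of pairs $(n,k)$ with $n\to\infty$, and condition on $\{\xi^*(n)\le k\}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $d=4$ and $g_k(\log n)^3\to0$, then $S^{(n)}$ converges in law to standard Brownian motion. This applies whenever $k\ge4\alpha\log\log n$.
\item If $d\ge5$, there are $k_0=k_0(d)$ and constants $D_k>0$, with $D_k\to1$ as $k\to\infty$, such that $D_k^{-1/2}S^{(n)}$ converges in law to standard Brownian motion whenever $k\ge k_0$. In particular $k$ may be fixed. Moreover, there are $C=C(d)$ and constants $\mu_k$ such that
\[
\mu_k^n\le\PP(\xi^*(n)\le k)\le(1+Cg_k)\,\mu_k^n\qquad\text{for all }n\ge0,\ k\ge k_0 .
\]
\end{enumerate}
\end{theorem}

The closest earlier results concern two-body interactions. For lattice walks with a weak penalty on each self-intersection, convergence to the Edwards measure was proved by Stoll \cite{Sto} in $d=2$. For $d=3$, Bovier, Felder and Fr\"ohlich \cite{BFF} proved tightness of approximate polymer measures, and the lattice approximation is the subject of a preprint of Albeverio, Bolthausen and Zhou; see the account in \cite[Section 1.1]{AKLN}. For $d\ge5$, Gaussian behavior of weakly and strictly self-avoiding walks was obtained by the lace expansion \cite{BS,HS}. In our problem the constraint is hard and involves $k+1$ visits at once. The two-body interaction in \eqref{eq:nu} appears only in the limit.

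\subsection{Gluing and proof strategy}

The value of $g_k$ can be explained as follows. Per unit time, a long walk creates about $\gamma^2r^{a-1}$ sites with exactly $a$ visits. Two strands that each obey the constraint violate it together when they share a site with multiplicities $a+a'>k$. This suggests that violations occur at rate
\begin{equation}\label{eq:gsum}
\sum_{1\le a,a'\le k,\ a+a'>k}\gamma^4r^{a+a'-2}=\big(1+O(1/k)\big)\,g_k
\end{equation}
per intersection of the strands. In $\Z^3$, two strands of length $n$ have of order $\sqrt n$ intersections.

The difficulty is that this computation must be justified under a conditioning of probability $\exp\{-n^{1/2+o(1)}\}$, and that the limit has no density with respect to $\nu_0$. We therefore compare a conditioned walk of length $s+t$ with the concatenation of two independent \emph{conditioned} walks of lengths $s$ and $t$. The cost in \eqref{eq:LZ} cancels in this comparison. The proof has three parts.

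First, an induction on the length gives Gaussian bounds and a local limit theorem, as long as the concatenation is likely to obey the constraint. Second, in the regime of Theorem~\ref{thm:three}, the number of violations created by concatenation is asymptotically Poisson given the two limiting paths. Its mean is $\lambda$ times their intersection local time. Hence all subsequential limits satisfy an exact gluing identity. Third, this identity has at most one solution with Gaussian bounds and Gaussian behavior at short times (Theorem~\ref{thm:unique}).

The use of repulsion to close a priori Gaussian bounds is in the spirit of \cite{BFF,Bol}. Other inductions on scales that avoid the lace expansion appear in \cite{DMPS,EK}. The second part uses Chen's characterization of the Poisson law \cite{Chen} and, as in \cite{LZ1}, a two-point estimate from \cite{CFRRS}. The third part ends with a Lindeberg replacement.

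\begin{remark}
Theorem~\ref{thm:three} locates the level at which Brownian behavior first fails as $k$ decreases. We prove nothing about the regime $\sqrt n\,g_k\to\infty$ in $d=3$, where one expects the scaling limit of the three-dimensional self-avoiding walk. Nor do we treat $d=4$ below the range of Theorem~\ref{thm:high}(a).
\end{remark}

\subsection{Organization}

Section~\ref{sec:families} introduces the gluing identity and proves uniqueness. Section~\ref{sec:apriori} contains the a priori estimates. Theorems~\ref{thm:three} and \ref{thm:high} are proved in Section~\ref{sec:main}, subject to a limit theorem for the gluing weight whose proof occupies Section~\ref{sec:glue}.

\section{Polymer families}\label{sec:families}

\subsection{Basic definitions}

Paths start at the origin unless they are viewed as pieces of a longer path. The \emph{displacement} of a piece is its final position minus its initial position. We write $\omega\circ\omega'$ for concatenation, with $\omega'$ translated to start at the end of $\omega$. A product $m\otimes m'$ of path measures is identified with its image under concatenation.

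The \emph{reversal} of a path of duration $t$ is $u\mapsto\omega_{t-u}-\omega_t$. A path measure is \emph{symmetric} if it is invariant under reversal and under $\omega\mapsto-\omega$. We write $m[F]=\int F\,dm$, and $\|m\|$ for the total variation norm.

We shall use the following discrete form of a lemma of Skof \cite{Skof}.

\begin{lemma}\label{lem:add}
If $a_0=0$ and $|a_{i+j}-a_i-a_j|\le\eps$ whenever $i+j\le L$, then $|a_i-ia_L/L|\le3\eps$ for $0\le i\le L$.
\end{lemma}

\begin{proof}
We may assume $a_L=0$. Let $M=\max_i|a_i|$. For $i\le L/2$ we have $|a_i|\le(M+\eps)/2$, and for $i>L/2$ we have $|a_i|\le|a_{L-i}|+\eps$. Hence $M\le(M+3\eps)/2$.
\end{proof}

In the rest of this section paths are continuous and take values in $\R^3$. Let $W^\sigma$ be the law of Brownian motion whose position at time $t$ has density $\varphi_{\sigma t}$.

\begin{definition}
For a finite signed path measure $m$, let $\|m\|_{l,\sigma}$ be the least $c\in[0,\infty]$ such that $|m[h]|\le c\,W^\sigma[h]$ for every bounded $h\ge0$ that depends only on the positions at $l$ times. We call $m$ \emph{tame} if, for some $\sigma$, these numbers are finite for all $l$.
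\end{definition}

Note that $\|m\|_{l,\sigma'}\le(\sigma'/\sigma)^{3l/2}\|m\|_{l,\sigma}$ for $\sigma'\ge\sigma$, so $\sigma$ can always be increased.

\subsection{Intersection local times}

The classical $L^2$ construction of intersection local time \cite{GHR} applies to tame measures. For a tame $m\ge0$ of duration $s$, let $\Gamma^m_l$ be the density of $(\omega_{u_1},\dots,\omega_{u_l})$ under $m$, integrated over $(u_1,\dots,u_l)\in[0,s]^l$. Then $\Gamma_l^m\le\|m\|_{l,\sigma}\Gamma_l^{W^\sigma}$. Ordering the times gives
\[
\|\Gamma^{W^\sigma}_l\|_2\le l!\,\Big\|\int_0^s\varphi_{\sigma u}\,du\Big\|_2^l\le C(l,\sigma)\,s^{l/4}.
\]
Let $m'\ge0$ be tame of duration $t$. For $z\in\R^3$ put $I_z^\eps:=\int_0^s\int_0^t\varphi_\eps(\omega_u-\omega'_v-z)\,dv\,du$. Then
\begin{equation}\label{eq:moment}
(m\otimes m')[I_z^{\eps_1}\cdots I_z^{\eps_l}]
=\big\langle\Gamma_l^m*(\varphi_{\eps_1}\otimes\dots\otimes\varphi_{\eps_l}),\ \Gamma_l^{m'}(\cdot-(z,\dots,z))\big\rangle_{L^2}.
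\end{equation}
Consequently, uniformly in $\eps$ and $z$,
\begin{equation}\label{eq:Ibound}
(m\otimes m')[(I_z^\eps)^l]\le C(l,\sigma)\,\|m\|_{l,\sigma}\|m'\|_{l,\sigma}\,(st)^{l/4}.
\end{equation}
By \eqref{eq:moment} with $l=2$, the variables $I_z^\eps$ are Cauchy in $L^2$ as $\eps\to0$. By \eqref{eq:Ibound} they converge in every $L^l$.

For a path cut into consecutive pieces, let $I^\eps_{ij}$ be the integral of $\varphi_\eps(\omega_u-\omega_v)$ over times $u$ in piece $i$ and $v$ in piece $j$, where $i<j$. Suppose that the pieces are distributed according to a product of symmetric tame measures. Reversing piece $i$ and conditioning on the intermediate pieces shows that $I^\eps_{ij}$ satisfies \eqref{eq:Ibound} and converges in every $L^l$ to a limit $I_{ij}$. When several such products are compared, we define $I_{ij}$ under the product of the sums of their factors, so that one version serves for all.

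\subsection{Characterization by gluing}

\begin{definition}\label{def:family}
A \emph{polymer family} with coupling $\lambda\ge0$ is a family $(\bQ_t)_{t>0}$, where $\bQ_t$ is a symmetric probability measure on paths of duration $t$, with the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item For every $T$ there is $\sigma$ such that $\sup_{t\le T}\|\bQ_t\|_{l,\sigma}<\infty$ for all $l$.
\item For all $s,t>0$, $\bQ_{s+t}$ is proportional to $e^{-\lambda I_{12}}\,\bQ_s\otimes\bQ_t$.
\item The density $\bq_t$ of the endpoint under $\bQ_t$ satisfies $\|\bq_t-\varphi_t\|_1\to0$ as $t\to0$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:unique}
For each $\lambda\ge0$ there is at most one polymer family with coupling $\lambda$.
\end{theorem}

The two measures in (P2) are equivalent, and the mollified intersection local times are additive. Hence (P2) can be iterated:
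\begin{equation}\label{eq:iterate}
\bQ_{t_1+\dots+t_J}\ \propto\ e^{-\lambda V}\,\bQ_{t_1}\otimes\dots\otimes\bQ_{t_J},\qquad V:=\sum_{i<j}I_{ij}.
\end{equation}
Fix two polymer families $\bQ,\bQ'$ with the same coupling, and put $\Delta_t:=\bQ_t-\bQ'_t$. The main point is that they agree to all orders at short times.

\begin{proposition}\label{prop:orders}
For every $a\ge0$ there is $\sigma$ such that
\begin{equation}\label{eq:orders}
\sup_{t\le1}\,t^{-a}\|\Delta_t\|_{l,\sigma}<\infty\qquad\text{for all }l.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:unique} assuming Proposition~\ref{prop:orders}]
By (P2) it suffices to treat $t\le1$. Let $J$ be a power of two and $\tau=t/J$. For $0\le i\le J$ define
\[
M_i:=c^ie^{-\lambda V}\bQ_\tau^{\otimes i},\qquad M'_i:=c^ie^{-\lambda V}(\bQ'_\tau)^{\otimes i},
\]
where $c>0$ is chosen so that $\max(\|M_J\|,\|M'_J\|)=1$. By \eqref{eq:iterate}, $M_i=\|M_i\|\,\bQ_{i\tau}$. Therefore
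\[
\frac{\|M_{i+j}\|}{\|M_i\|\,\|M_j\|}=(\bQ_{i\tau}\otimes\bQ_{j\tau})[e^{-\lambda I_{12}}]\in[e^{-C},1],
\]
by Jensen's inequality and \eqref{eq:Ibound}. The same holds for $M'$. Lemma~\ref{lem:add} shows that all $\|M_i\|$ and $\|M_i'\|$, and in particular $c$, are bounded uniformly in $J$.

Let $F$ be a function of the positions at multiples of $\tau$, with $|F|\le1$. Replacing the pieces one at a time, we get
\[
|M_J[F]-M'_J[F]|\le C\sum_{i=1}^J\Big|\big(\bQ_{(i-1)\tau}\otimes\Delta_\tau\otimes\bQ'_{(J-i)\tau}\big)\big[Fe^{-\lambda I_{13}}\,e^{-\lambda(I_{12}+I_{23})}\big]\Big|.
\]
We bound each term with $I^\eps$ in place of $I$, uniformly in $\eps$. Expand the last exponential up to order four. By \eqref{eq:Ibound}, the remainder contributes at most $C\tau^{5/4}$. The factor $Fe^{-\lambda I^\eps_{13}}$ is bounded by one and depends on the middle piece only through its displacement. Thus the term of order $l\le4$ is a mixture of functions of $l+1$ positions of the middle piece. By \eqref{eq:orders} with $a=2$, it contributes at most
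\[
C\tau^2\,\big(\bQ_{(i-1)\tau}\otimes W^\sigma\otimes\bQ'_{(J-i)\tau}\big)[(I^\eps_{12}+I^\eps_{23})^l]\le C\tau^2 .
\]
Hence $|M_J[F]-M'_J[F]|\le C\tau^{1/4}$. Taking $F=1$ shows that both masses tend to one as $J\to\infty$. It follows that $\bQ_t$ and $\bQ'_t$ have the same marginals at dyadic fractions of $t$, so they coincide.
\end{proof}

For Proposition~\ref{prop:orders} we need a Brownian estimate. Cut $[0,t]$ into $J$ intervals of lengths $t_1,\dots,t_J>0$. Let $x=(x_1,\dots,x_J)$ be the displacements of the pieces, and let $V^\eps=\sum_{i<j}I^\eps_{ij}$.

\begin{lemma}\label{lem:bridge}
For every function $h\ge0$ of $x$,
\[
W^\sigma[(V^\eps)^lh]\le C(J,l,\sigma)\,t^{l/2}\,W^{2\sigma}[h].
\]
\end{lemma}

\begin{proof}
Cut each piece at its midpoint. It suffices to replace $V^\eps$ by the mollified intersection local time of one half of piece $i$ with one half of piece $j\ne i$. View each of these halves from the endpoint of the piece that it contains. The joint law of the first half $\omega$ and of $x_i$ is then
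\[
W^\sigma(d\omega)\,\varphi_{\sigma t_i/2}(\pm x_i-\omega_{t_i/2})\,dx_i,
\]
and likewise for $j$. The relative position $z$ of the two base points is a function of $x$. For fixed $x$, apply the Cauchy--Schwarz inequality, using \eqref{eq:Ibound} with exponent $2l$ and
\[
W^\sigma\big[\varphi_{\sigma t_i/2}(\pm x_i-\omega_{t_i/2})^2\big]\le Ct_i^{-3/2}\varphi_{\sigma t_i}(x_i)=C'\varphi_{2\sigma t_i}(x_i)^2 .
\]
For the other pieces use $\varphi_{\sigma u}\le C\varphi_{2\sigma u}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:orders}]
The case $a=0$ is (P1). Assume \eqref{eq:orders} for some $a$, with $\sigma$ large enough that (P1) also holds for both families with $T=1$. We prove \eqref{eq:orders} for $a+1/4$.

\smallskip\noindent\emph{Step 1: reduction to endpoints.}
Cut $[0,t]$, $t\le1$, as above. Constants may depend on $J$ but not on the $t_i$. Let $f(x)$ be the density of the displacements under the signed measure $(e^{-\lambda V}-1)\bigotimes_i\bQ_{t_i}$, and define $f'$ in the same way from $\bQ'$. For $h=h(x)\ge0$, the function $(V^\eps)^lh$ is a mixture of nonnegative functions of at most $l+1$ positions in each piece. By telescoping and Lemma~\ref{lem:bridge},
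\begin{align*}
\textstyle\big(\bigotimes_i\bQ_{t_i}+\bigotimes_i\bQ'_{t_i}\big)[V^lh]&\le Ct^{l/2}\,W^{2\sigma}[h],\\
\textstyle\big|\big(\bigotimes_i\bQ_{t_i}-\bigotimes_i\bQ'_{t_i}\big)[V^lh]\big|&\le Ct^{a+l/2}\,W^{2\sigma}[h].
\end{align*}
Expand $e^{-\lambda V}-1$ with a remainder of order $l\ge2a+1$. This gives, almost everywhere,
\[
|f|+|f'|\le Ct^{1/2}\prod_i\varphi_{2\sigma t_i}(x_i),\qquad |f-f'|\le Ct^{a+1/2}\prod_i\varphi_{2\sigma t_i}(x_i).
\]
Put $\pi(x)=\prod_i\bq_{t_i}(x_i)$, and define $\pi'$ similarly. By \eqref{eq:iterate}, the density of $x$ under $\bQ_t$ is
\[
\pi+\frac{f-\pi\int f}{1+\int f},
\]
and the denominator is bounded below by Jensen's inequality. Since $|\pi-\pi'|\le Ct^a\prod_i\varphi_{\sigma t_i}(x_i)$, the density of $x$ under $\Delta_t$ is
\begin{equation}\label{eq:step1}
\pi(x)-\pi'(x)+O\Big(t^{a+1/2}\prod_i\varphi_{2\sigma t_i}(x_i)\Big).
\end{equation}

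\smallskip\noindent\emph{Step 2: endpoints.}
Let $d_t=\bq_t-\bq'_t$. For $t\le1/2$, formula \eqref{eq:step1} with two pieces of length $t$ gives
\begin{equation}\label{eq:double}
d_{2t}=d_t*(\bq_t+\bq'_t)+e_t,\qquad|e_t|\le Ct^{a+1/2}\varphi_{4\sigma t}.
\end{equation}
The function $e_t$ is even and has integral zero. Taking Fourier transforms,
\[
|\hat d_{2t}(\theta)|\le2|\hat d_t(\theta)|+Ct^{a+3/2}|\theta|^2.
\]
By (P1) and (P3), $|\hat d_t(\theta)|\le|\theta|^2\int|x|^2|d_t(x)|\,dx=o(t)$ as $t\to0$. Iteration therefore yields $|\hat d_t(\theta)|\le Ct^{a+3/2}|\theta|^2$, and hence $\|d_t*\varphi_t\|_\infty\le Ct^{a-1}$.

The function $D(t):=t^{3/2}\|d_t\|_\infty$ is bounded by (P1). From \eqref{eq:double},
\[
D(2t)\le2^{3/2}\,\|\bq_t+\bq'_t-2\varphi_t\|_1\,D(t)+Ct^{a+1/2}.
\]
By (P3), the coefficient of $D(t)$ is at most $1/2$ for small $t$. Thus $D(t)\le Ct^{a+1/2}$ for $t\le1$. Interpolating this bound with $|d_t|\le C\varphi_{\sigma t}$, we obtain
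\[
|d_t|\le Ct^{a+1/4}\varphi_{\sigma't},\qquad\sigma':=(4a+2)\sigma .
\]
Inserting this into \eqref{eq:step1} proves \eqref{eq:orders} with $a+1/4$ and $\sigma'$.
\end{proof}

\section{Gluing estimates for conditioned walks}\label{sec:apriori}

\subsection{Two models}

In order to identify the limit with $\nu_\lambda$, we treat the conditioned walk and the approximation \eqref{eq:nu} together. In both models the duration $n$ is an integer.

In the \emph{lattice model}, $P_n$ is the law of $(S_i)_{i\le n}$, the weight is $w_n=\one\{\xi^*(n)\le k\}$, and $g=g_k$. A path of weight one is called \emph{admissible}.

In the \emph{cutoff model}, $d=3$, $P_n$ is the measure $W^{1/3}$ on $[0,n]$, $g>0$ is a parameter, and
\[
w_n=\exp\Big\{-g\iint_{0\le u,\ u+1\le v\le n}\delta(\omega_v-\omega_u)\,du\,dv\Big\}.
\]

In both cases let $Z_n=P_n[w_n]$ and $Q_n=w_nP_n/Z_n$. Let $p_n$ and $q_n$ be the endpoint densities of $P_n$ and $Q_n$, with respect to counting or Lebesgue measure. The measures $Q_n$ are symmetric, $Q_1=P_1$, and $w_{s+t}(\omega\circ\omega')\le w_s(\omega)w_t(\omega')$. Define the \emph{gluing cost}
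\[
\eta(s,t):=1-\frac{Z_{s+t}}{Z_sZ_t}\in[0,1).
\]
Then
\begin{equation}\label{eq:dom}
(1-\eta(s,t))\,Q_{s+t}\le Q_s\otimes Q_t,\qquad\|Q_{s+t}-Q_s\otimes Q_t\|\le2\eta(s,t).
\end{equation}

We say that $\cH(L,K)$ holds if, for all $s+t\le L$ and $1\le n\le L$,
\[
Z_sZ_t\le KZ_{s+t},\qquad\|q_n\|_\infty\le Kn^{-d/2},\qquad Q_n[|\omega_n|^4]\le Kn^2 .
\]
The first condition gives $Q_{s+t}\le K\,Q_s\otimes Q_t$. Let $B(n)$ be $\sqrt n$, $\log(2+n)$ or $1$ according as $d=3$, $d=4$ or $d\ge5$. Put
\[
\vartheta(n):=\begin{cases}\sqrt{gB(n)},&d=3,4,\\ \min(\sqrt g,\,n^{-1/8}),&d\ge5,\end{cases}
\qquad\Theta(n):=\sum_{j\ge0:\ 2^j\le n}\vartheta(2^j).
\]
For $d=3$ we have $\Theta(n)\asymp(g\sqrt n)^{1/2}$. The goal of this section is the following theorem.

\begin{theorem}\label{thm:apriori}
There are positive constants $K_0,k_0,\delta_0,C$ and a nondecreasing function $\varpi$ with $\varpi(0+)=0$, depending only on $d$, with the following property. Suppose that $\Theta(L)\le\delta_0$ and, in the lattice model, that $k\ge k_0$. Then $\cH(L,K_0)$ holds, and for $1\le n\le L$,
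\begin{gather}
\|q_n-p_n\|_1\le\varpi(\Theta(n)),\label{eq:lclt}\\
q_n(x)\le Cn^{-3/2}e^{-|x|^2/(Cn)}\qquad\text{if }d=3.\label{eq:gauss}
\end{gather}
\end{theorem}

In the next two subsections we assume $\cH(L,K)$. Constants depend only on $d$ and $K$, and in the lattice model $k$ is at least such a constant.

\subsection{Local times of the conditioned walk}

For a lattice path, let $\ell_x$ be the number of visits to $x$ and $T_x$ the time of the first visit. For a set of times $\mathcal J\subset[0,L]$, put $G_{\mathcal J}=\sum_{u\in\mathcal J}q_u$, and write $G_n=G_{[0,n]}$. By $\cH(L,K)$, uniformly in $z$ and in $1\le m\le L$,
\begin{equation}\label{eq:bubble}
\sum_xq_u(x)q_v(x+z)\le C(1+u\vee v)^{-d/2},\qquad\sum_xG_m(x)G_L(x+z)\le CB(m).
\end{equation}

Let $x\ne y$. A free walk started at $x$ hits $y$ with probability $t_{xy}\le r$, since it must first reach a neighbor of $y$. By the last-exit decomposition it returns to $\{x,y\}$ with probability $1-\gamma/(1+t_{xy})$; see also \cite[(4.1)]{CFRRS}. This is at most
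\[
r_2:=\frac{2r}{1+r},\qquad\text{and}\qquad r<r_2<\sqrt r .
\]

\begin{lemma}\label{lem:thick}
In the lattice model, for $m\le n\le L$, $1\le a,a'\le k$ and $h>0$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $Q_n(\ell_x\ge a,\ T_x\in\mathcal J)\le Cr^aG_{\mathcal J}(x)$;
\item $Q_n(\ell_x\ge a,\ \text{two successive visits to $x$ are more than $h$ apart})\le Ckh^{-1/2}r^aG_n(x)$;
\item $Q_n(\ell_x\ge a,\ \ell_y\ge a',\ 0<T_y-T_x\le m)\le Cr^{a+a'}G_n(x)G_m(y-x)$ if $|x-y|>k^4$;
\item $Q_n(\ell_x+\ell_y\ge a+a')\le Cr_2^{a+a'}(G_n(x)+G_n(y))$ if $x\ne y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We shall cut the path up to $2k$ times, so we cannot afford a factor $K$ per cut. Put $\zeta=-L^{-1}\log Z_L$. By Lemma~\ref{lem:add},
\begin{equation}\label{eq:fug}
K^{-3}\le e^{\zeta n}Z_n\le K^3\qquad(n\le L).
\end{equation}
A union bound gives $1-Z_v\le(v+1)r^k$. Taking $v=\min(L,\lfloor r^{-k/2}\rfloor)$, and using \eqref{eq:fug} if $v<L$, we find $0\le\zeta\le Cr^{k/2}$.

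Give a path $\omega$ of length $v\le L$ the \emph{mass} $e^{\zeta v}w_v(\omega)P_v(\omega)$. Mass is submultiplicative under concatenation, and by \eqref{eq:fug} it is within a factor $K^3$ of $Q_v(\omega)$. Paths with a given displacement and of length greater than $h$ have total mass at most $C\sum_{v>h}v^{-d/2}\le Ch^{-1/2}$. A path of length at most $k^4$ has mass at most $e^{\zeta k^4}\le1+Ck^{-2}$ times its free probability. Hence the excursions from $x$ back to $x$ have total mass at most $\tilde r:=r+Ck^{-2}$. Likewise, the paths from $x$ stopped on their next visit to $\{x,y\}$ have total mass at most $r_2+Ck^{-2}$. Raising these bounds to a power at most $2k$ loses only a constant factor relative to the powers of $r$ and $r_2$.

For (i), cut at the first $a$ visits to $x$. The initial piece contributes at most $CG_{\mathcal J}(x)$ and the excursions at most $\tilde r^{a-1}$. The last piece, whose length is determined by the others, contributes at most $K^3$. The proof of (iv) is the same. For (ii), sum over the exact value of $\ell_x\in[a,k]$. There are at most $k$ choices for the long excursion, and it contributes at most $Ch^{-1/2}$.

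For (iii), fix the exact values $\ell_x=b$ and $\ell_y=b'$, both at most $k$, and cut at all visits to $\{x,y\}$. The sequence of visited sites starts with $x$. There are at most $k^{j-1}$ such sequences with $j\ge1$ switches between $x$ and $y$. The first switch has length at most $m$ and contributes at most $CG_m(y-x)$. Every other switch has length greater than $k^4$ and contributes at most $Ck^{-2}$. The total is at most
\[
CG_n(x)G_m(y-x)\,\tilde r^{\,b+b'-2}\sum_{j\ge1}\Big(\frac{C}{k\tilde r}\Big)^{j-1}.
\]
Summing over $b\ge a$ and $b'\ge a'$ gives (iii).
\end{proof}

\subsection{The effect of one gluing}

Given two admissible paths from the origin, with local times $\ell$ and $\ell'$, call a site $x$ \emph{overloaded} if $\ell_x+\ell'_x>k$. In that case $\ell_x\ge a$ and $\ell'_x\ge k+1-a$ for some $a\in[1,k]$. Summing the bounds of Lemma~\ref{lem:thick} over $a$ produces the factor $kr^{k+1}\le Cg$. When two pieces are concatenated, we apply this terminology after reversing the first, so that both start at the junction.

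\begin{lemma}\label{lem:cost}
In both models, $\eta(s,t)\le CgB(s\wedge t)$ for $1\le s,t\le L$.
\end{lemma}

\begin{proof}
In the lattice model, $\eta(s,t)$ is the probability under $Q_s\otimes Q_t$ that the concatenation is not admissible. This requires an overloaded site. By Lemma~\ref{lem:thick}(i), the probability is at most $Cg\sum_xG_s(x)G_t(x)$, and \eqref{eq:bubble} applies.

In the cutoff model, $\eta(s,t)\le g\,(Q_s\otimes Q_t)[I_{12}]$. Cutting at the two integers adjacent to $u$ shows that $\omega_u$ has density at most $Cu^{-3/2}$ under $Q_s$. Hence
\[
(Q_s\otimes Q_t)[I_{12}]\le C\int_0^s\int_0^t(u\vee v)^{-3/2}\,dv\,du\le C\sqrt{s\wedge t}.\qedhere
\]
\end{proof}

For $d\ge5$ and fixed $k$, this bound is small but not summable over dyadic scales. The next lemma shows that the effect of gluing is then confined to the vicinity of the junction.

\begin{lemma}\label{lem:decouple}
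Let $d\ge5$, $1\le s,t\le L$, and let $h\ge1$ be an integer. The laws under $Q_{s+t}$ and under $Q_s\otimes Q_t$ of the steps made outside the time interval $[s-2h,s+2h]$ differ by at most $Ch^{-1/2}$ in total variation.
\end{lemma}

\begin{proof}
Put $\iota=gk^2$, which tends to zero as $k\to\infty$. Let $\chi$ be the indicator that the part of the concatenation within time $h$ of the junction is admissible. If $\chi\ne w_{s+t}$, one of the two paths visits an overloaded site $x$ more than $h$ steps from the junction. For that path, either $T_x>h/2$ or two successive visits to $x$ are more than $h/(2k)$ apart. By Lemma~\ref{lem:thick}(i),(ii) and \eqref{eq:bubble}, this has probability at most $C\iota h^{-1/2}$. By Lemma~\ref{lem:cost}, $c:=(Q_s\otimes Q_t)[\chi]\ge1/2$. Thus
\begin{equation}\label{eq:local}
\|Q_{s+t}-c^{-1}\chi\,Q_s\otimes Q_t\|\le C\iota h^{-1/2}.
\end{equation}

Consider the joint law under $Q_n$ of the steps before time $u$ and the steps after time $u+h$. Let $\psi(h)$ be its largest total variation distance from the product of its marginals, over all $u$ and all $n\le L$. The function $\psi$ is nonincreasing. The distance of a law from the product of its marginals is at most three times its distance from any product probability measure. In particular $\psi(1)\le C\iota$, by \eqref{eq:dom} and Lemma~\ref{lem:cost}.

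Let $A$ denote the steps before time $s-2h$ and $A'$ those after time $s+2h$. Let $m$ and $m'$ be their laws under $Q_s\otimes Q_t$. Under $Q_s$, the joint law of $A$ and the last $h$ steps is the product of its marginals plus a signed measure with zero marginals and norm at most $\psi(h)$. The same is true on the other side. Hence the image of $\chi\,Q_s\otimes Q_t$ under $(A,A')$ is
\[
c\,m\otimes m'+f\otimes m'+m\otimes f'+f''=c^{-1}(cm+f)\otimes(cm'+f')+O(\psi(h)^2),
\]
where $\|f\|,\|f'\|\le\psi(h)$ and $\|f''\|\le\psi(h)^2$. The measures $cm+f$ and $cm'+f'$ are the marginals of this image, so they are nonnegative and have mass $c$.

Together with \eqref{eq:local}, applied when $s+t\le L$, the right-hand side gives
\[
\psi(4h)\le C\psi(h)^2+C\iota h^{-1/2}.
\]
For small $\iota$, induction yields $\psi(4^j)\le C'\iota2^{-j}$, so $\psi(h)\le Ch^{-1/2}$. The lemma now follows from \eqref{eq:local} and the left-hand side of the decomposition.
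\end{proof}

\begin{lemma}\label{lem:fourier}
In both models, if $1\le s,t\le L$, $n=s+t$ and $\eta(s,t)\le1/2$, then
\[
|\hat q_n(\theta)-\hat q_s(\theta)\hat q_t(\theta)|\le C\vartheta(n)\,n|\theta|^2 .
\]
\end{lemma}

\begin{proof}
By symmetry, we must compare the means of $1-\cos(\theta\cdot\omega_n)$ under $Q_n$ and $Q_s\otimes Q_t$. Under both measures $|\omega_n|^4$ has mean at most $Cn^2$. The Cauchy--Schwarz inequality and \eqref{eq:dom} give the bound $C\sqrt{\eta(s,t)}\,n|\theta|^2$, and we apply Lemma~\ref{lem:cost}.

For $d\ge5$ we also need the bound $Cn^{7/8}|\theta|^2$. Take $h=\lceil\sqrt n\rceil$ and write $\omega_n=x+y$, where $y$ is the sum of the steps in $[s-2h,s+2h]$. Under both measures, $|y|^4$ has mean at most $Ch^2$. Removing $y$ changes the cosine by at most $|\theta|^2|y|(|x|+|y|)$, which has mean at most $Cn^{3/4}|\theta|^2$. By Lemma~\ref{lem:decouple} and Cauchy--Schwarz, the two means of $1-\cos(\theta\cdot x)$ differ by at most $Ch^{-1/4}n|\theta|^2$.
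\end{proof}

\subsection{Proof of Theorem~\ref{thm:apriori}}

We use induction on $L$. The constant $K_0\ge20$ is specified below in terms of $d$ alone, and $k_0,\delta_0$ are chosen afterwards. Clearly $\cH(1,K_0)$ holds. Assume $\cH(L-1,K_0)$ and $\Theta(L)\le\delta_0$. By Lemma~\ref{lem:cost},
\begin{equation}\label{eq:etasmall}
\eta(s,t)\le C_1\Theta(L)^2\le1/10\qquad(s+t\le L),
\end{equation}
where $C_1$ denotes constants depending on $K_0$. This gives the first condition in $\cH(L,K_0)$.

For $n\ge2$ write $n'=\lfloor n/2\rfloor$ and $n''=\lceil n/2\rceil$. Halving repeatedly and using Lemma~\ref{lem:fourier} and $q_1=p_1$, we obtain
\begin{equation}\label{eq:low}
|\hat q_n(\theta)-\hat p_n(\theta)|\le C_1\Theta(n)\,n|\theta|^2\qquad(n\le L).
\end{equation}

\smallskip\noindent\emph{Fourth moment.}
For small $\delta_0$, \eqref{eq:low} gives $Q_n[|\omega_n|^2]\le2n$. Since $L'^2+L''^2\le\frac59L^2$, \eqref{eq:dom} and symmetry yield
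\[
Q_L[|\omega_L|^4]\le\tfrac{10}9\big(\tfrac59K_0+6\big)L^2\le K_0L^2 .
\]

\smallskip\noindent\emph{High frequencies.}
Let $|\theta|_*$ be the distance from $\theta$ to the set where $|\hat p_1|=1$. This set is $\{0\}$ in the cutoff model, and $\{0,(\pi,\dots,\pi)\}+2\pi\Z^d$ in the lattice model. We have $|\hat p_n(\theta)|\le e^{-cn|\theta|_*^2}$. By parity, \eqref{eq:low} holds with $|\theta|_*$ in place of $|\theta|$.

Given $\kappa\in(0,1/2)$, define $A$ by $e^{-cA}=\kappa/2$. We claim that if $\Theta(L)$ is small enough in terms of $\kappa$ and $K_0$, then
\begin{equation}\label{eq:highfreq}
|\hat q_n(\theta)|\le\kappa\qquad\text{whenever }n\le L\text{ and }n|\theta|_*^2\ge A .
\end{equation}
This is clear for $n=1$, and it follows from \eqref{eq:low} if $n|\theta|_*^2\le3A$. In the remaining case $n'|\theta|_*^2\ge A$. Induction on $n$, with \eqref{eq:dom} and \eqref{eq:etasmall}, then gives $|\hat q_n(\theta)|\le\kappa^2+2\eta(n',n'')\le\kappa$.

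\smallskip\noindent\emph{Supremum bound.}
For $L=2$ use $q_2\le2p_2$ and take $K_0\ge2^{1+d/2}$. For $L\ge3$, write $L=n_1+n_2+n_3$ with all $n_i\ge L/5$. Then $q_L\le2\,q_{n_1}*q_{n_2}*q_{n_3}$. By Fourier inversion, \eqref{eq:highfreq} for $n_1$, and Plancherel's identity,
\[
\|q_L\|_\infty\le C_d(A/L)^{d/2}+2\kappa\|q_{n_2}\|_2\|q_{n_3}\|_2\le\big(C_dA^{d/2}+2\kappa\,5^{d/2}K_0\big)L^{-d/2}.
\]
Choose $\kappa=5^{-d/2}/4$ and $K_0\ge2C_dA^{d/2}$. This proves $\cH(L,K_0)$ and closes the induction.

\smallskip\noindent\emph{Proof of \eqref{eq:lclt}.}
All errors in this paragraph are uniform as $\Theta(n)\to0$. By \eqref{eq:low} and \eqref{eq:highfreq}, with $L=n$ and $\kappa$ arbitrarily small, $\max_{m\le n}\|\hat q_m-\hat p_m\|_\infty=o(1)$. For $n\ge3$ split $n$ into three parts as above, and put $q=q_{n_1}*q_{n_2}*q_{n_3}$. Telescoping and Plancherel's identity give $\|q-p_n\|_\infty=o(n^{-d/2})$. Both densities have second moment at most $2n$, so $\|q-p_n\|_1=o(1)$. Finally, $\|q_n-q\|_1=o(1)$ by \eqref{eq:dom}. The case $n\le2$ is immediate from \eqref{eq:dom}.

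\smallskip\noindent\emph{Proof of \eqref{eq:gauss}.}
Let $\Lambda_n=\log Q_n[\cosh(\theta\cdot\omega_n)]$. Apply \eqref{eq:dom} to the nonnegative function $\cosh(\theta\cdot\omega_n)-1$, and use $1+by\le(1+y)^b$ for $b\ge1$, $y\ge0$. This gives
\[
\Lambda_n\le\frac{\Lambda_{n'}+\Lambda_{n''}}{1-\eta(n',n'')}.
\]
For $d=3$, the gluing costs along successive halvings have sum at most $C_1\Theta(n)^2$. Hence $\Lambda_n\le2n\Lambda_1\le n|\theta|^2$ for all $\theta$, so $\omega_n$ has Gaussian tails. In the bound $q_n(x)\le2\,q_{n'}*q_{n''}(x)$, one of the two displacements has length at least $|x|/2$. Using the tail bound for that one and the supremum bound for the other proves \eqref{eq:gauss}. \qed

\section{Proofs of Theorems~\ref{thm:three} and \ref{thm:high}}\label{sec:main}

Under $\cH(n,K)$, cutting at integer times $u<v$ gives
\begin{equation}\label{eq:tight}
Q_n[|\omega_v-\omega_u|^4]\le K^3(v-u)^2 .
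\end{equation}
This implies tightness after diffusive rescaling.

\subsection{The Brownian regimes}

\begin{proof}[Proof of Theorem~\ref{thm:high}\textup{(a)}, and of Theorem~\ref{thm:three} for $\lambda=0$]
In both cases $\Theta(n)\to0$ and $k\to\infty$, so Theorem~\ref{thm:apriori} applies. Cut $[0,n]$ into a fixed number of intervals. By Lemma~\ref{lem:cost}, \eqref{eq:dom} and \eqref{eq:lclt}, the joint laws of the displacements under $Q_n$ and $P_n$ differ by $o(1)$ in total variation. The conclusion follows from \eqref{eq:tight} and the central limit theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}\textup{(b)}]
Here $\Theta(\infty)\le C\sqrt g\log(2/g)$. For large $k$, Theorem~\ref{thm:apriori} therefore gives $\cH(L,K_0)$ for every $L$. The sequence $Z_n$ is submultiplicative, and $(1-Cg)Z_n$ is supermultiplicative by Lemma~\ref{lem:cost}. Fekete's lemma gives the stated bounds on $Z_n=\PP(\xi^*(n)\le k)$.

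Let $v(n)=Q_n[|\omega_n|^2]$. Letting $\theta\to0$ in Lemma~\ref{lem:fourier} gives
\[
|v(s+t)-v(s)-v(t)|\le C(s+t)^{7/8}.
\]
By Lemma~\ref{lem:add}, $|v(n)/n-v(L)/L|\le CL^{-1/8}$ for $L/2\le n\le L$. Hence $v(n)/n=D_k+O(n^{-1/8})$ for some $D_k$, uniformly in $k$. By \eqref{eq:low}, $|D_k-1|\le C\Theta(\infty)$, which tends to zero as $k\to\infty$. We enlarge $k_0$ so that $D_k\ge1/2$.

Cut $[0,n]$ into a fixed number of intervals of lengths $n_i\asymp n$. Apply Lemma~\ref{lem:decouple} at the successive junctions with $h=\lceil\sqrt n\rceil$. The omitted steps are negligible by \eqref{eq:tight}. Thus the rescaled displacements have the same limit points as independent variables with laws $q_{n_i}$. By lattice symmetry, $q_{n_i}$ is centered with covariance $d^{-1}v(n_i)\,\mathrm{Id}$. By \eqref{eq:tight}, second moments pass to the limit. Every limit point of $D_k^{-1/2}S^{(n)}$ is therefore a centered continuous process with independent increments and covariance $t\,\mathrm{Id}$, that is, a standard Brownian motion.
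\end{proof}

\subsection{The critical window}

From now on $d=3$. We consider either model along a sequence $N\to\infty$ with
\[
\sqrt{27N}\,g\longrightarrow\lambda\in(0,\infty).
\]
In the cutoff model we take $g=\lambda/\sqrt{27N}$. Paths are rescaled to $u\mapsto\sqrt{3/N}\,\omega_{Nu}$. When $n/N\to t>0$, we write $Q_n\Rightarrow\bQ_t$ for weak convergence after this rescaling and a linear time change onto $[0,t]$. By Brownian scaling, the rescaled $Q_N$ in the cutoff model is exactly $\nu_{\lambda,1/N}$.

Call $T>0$ \emph{good} if there is $K$ such that $\cH(\lfloor TN\rfloor,K)$ holds for all large $N$. Small $T$ are good by Theorem~\ref{thm:apriori}. If $T$ is good, cutting into boundedly many pieces extends \eqref{eq:gauss} to all $n\le TN$, with a constant depending on $T$. The rescaled measures $Q_n$ with $n\le TN$ are tight. Cutting at any $l$ given times shows that their limit points are tame, with bounds depending only on $T$ and $l$. They are also symmetric.

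The remaining input is the following theorem, proved in Section~\ref{sec:glue}.

\begin{theorem}\label{thm:glue}
Let $T$ be good. Let $n,n'\le TN$ satisfy $n/N\to s>0$ and $n'/N\to t>0$, and suppose that $Q_n\Rightarrow\bQ_s$ and $Q_{n'}\Rightarrow\bQ'_t$. Then, in either model,
\[
(1-\eta(n,n'))\,Q_{n+n'}\ \Rightarrow\ e^{-\lambda I_{12}}\,\bQ_s\otimes\bQ'_t .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:three} for $\lambda>0$, assuming Theorem~\ref{thm:glue}]
We first show that every $T$ is good. Let $T$ be good and $L=\lfloor TN\rfloor$. We claim that $1-\eta(n,n')\ge c>0$ for all $n,n'\le L$ and all large $N$. Otherwise $\eta(n,n')\to1$ along a subsequence. By Lemma~\ref{lem:cost}, $n/N$ and $n'/N$ then stay away from zero. Along a further subsequence Theorem~\ref{thm:glue} applies, and $1-\eta(n,n')$ tends to the mean of $e^{-\lambda I_{12}}$. This mean is positive, a contradiction.

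If $n>L$ and $n+n'\le2L$, then
\[
Z_nZ_{n'}\le Z_LZ_{n-L}Z_{n'}\le KZ_LZ_{n+n'-L}\le Kc^{-1}Z_{n+n'}.
\]
The other two conditions of $\cH(2L,K')$ follow, for a suitable $K'$, by cutting in half. Hence $3T/2$ is good, and so every $T$ is good.

Any subsequence has a further subsequence along which $Q_{\lfloor tN\rfloor}\Rightarrow\bQ_t$ for all rational $t$. Now let $n/N\to t$ with $t>0$ real, and let $t'<t$ be rational. By \eqref{eq:dom} and Lemma~\ref{lem:cost}, the restriction to $[0,t']$ of any limit point of $Q_n$ is within $C\sqrt{t-t'}$ of $\bQ_{t'}$ in total variation. So the limit point is unique and depends only on $t$. Call it $\bQ_t$.

The family $(\bQ_t)$ satisfies (P1), as noted above. It satisfies (P2) by Theorem~\ref{thm:glue}. It satisfies (P3) by \eqref{eq:lclt}, since total variation distance is lower semicontinuous under weak convergence. By Theorem~\ref{thm:unique}, it depends neither on the subsequence nor on the model. In the cutoff model $\bQ_1=\lim_N\nu_{\lambda,1/N}=\nu_\lambda$. Hence $Q_N\Rightarrow\nu_\lambda$ in the lattice model as well.
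\end{proof}

\section{Proof of Theorem~\ref{thm:glue}}\label{sec:glue}

We reverse the first path. Thus $\omega$ and $\omega'$ are independent paths from the origin with laws $Q_n$ and $Q_{n'}$. In this section $\PP$ and $\EE$ refer to their joint law or to its limit. We write $I^\eps$ and $I$ for the mollified and exact intersection local times of the rescaled paths. Constants may depend on $T,K,\lambda,s,t$, and $o(1)$ refers to $N\to\infty$. The symbol $\varpi_1$ denotes a nondecreasing function with $\varpi_1(0+)=0$, which may change from line to line.

\subsection{The cutoff model}

We work in rescaled units. Cutting at the multiples of $1/N$ adjacent to given times and using \eqref{eq:gauss}, we see that $Q_n$ and $Q_{n'}$ are tame, uniformly in $N$. The density of $(1-\eta(n,n'))Q_{n+n'}$ with respect to $Q_n\otimes Q_{n'}$ is $e^{-\lambda(I-R)}$. Here $0\le R\le I$ comes from times within $1/N$ of the junction, so $\EE R\le CN^{-1/2}$ by \eqref{eq:Ibound}. Since $I^\eps$ is a continuous functional, it suffices to prove
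\begin{equation}\label{eq:unifI}
\lim_{\eps\to0}\limsup_{N\to\infty}\EE[(I-I^\eps)^2]=0 .
\end{equation}

Let $\Gamma=\Gamma_2^{Q_n}$. By \eqref{eq:moment},
\[
\EE[(I-I^\eps)^2]\le C\int\varphi_\eps(z)\,\|\Gamma(\cdot+z,\cdot)-\Gamma\|_2\,dz .
\]
The kernels $\Gamma$ are dominated by one function in $L^2$, so their squares are uniformly integrable. Hence \eqref{eq:unifI} follows once we show that, for small $\tau>0$ and large $N$,
\begin{equation}\label{eq:equi}
\|\Gamma(\cdot+z,\cdot)-\Gamma\|_1\le\varpi_1(\tau)+C|z|\tau^{-1/2}\qquad\text{for all }z.
\end{equation}

Fix times $u,v$ with $u$ at distance more than $2\tau$ from $0$, $v$ and $n/N$. The other pairs contribute $O(\tau)$ to \eqref{eq:equi}. Cut the path at the multiples of $1/N$ nearest to $u-\tau$ and $u+\tau$. With respect to the product of the three corresponding measures $Q$, the measure $Q_n$ has a density bounded by $K^2$. Delete from this density the interaction of the middle piece with the two outer pieces. As in Lemma~\ref{lem:cost}, this changes the measure by at most $C\sqrt\tau$. The new density depends on the middle piece only through its displacement.

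Under the law $Q$ of the middle piece, its displacements before and after time $u$ have a joint law within $\varpi_1(\tau)$ of the Brownian one. This follows from \eqref{eq:dom} and \eqref{eq:lclt}, on cutting at the two grid points adjacent to $u$. Replace that joint law by the Brownian one, and condition on the outer pieces and on the displacement of the middle piece. Then $\omega_v$ is determined, and $\omega_u$ is Gaussian with variance of order $\tau$. Translating this Gaussian by $z$ changes it by at most $C|z|\tau^{-1/2}$. Integrating over $u$ and $v$ gives \eqref{eq:equi}.

\subsection{The lattice model: reduction to two propositions}

In the lattice model $kr^k\asymp g\asymp N^{-1/2}$, so $k\asymp\log N$. Let $X$ be the number of overloaded sites. We show that $X$ is asymptotically Poisson with mean $\lambda I$, conditionally on the limiting paths.

Let $J$ be a large power of two. Cut $\omega$ at the times $\lfloor in/J\rfloor$ and $\omega'$ at the times $\lfloor jn'/J\rfloor$. The resulting pieces, each including both its endpoints, are called \emph{cells}. Let $\rho$ be the probability distribution on $\Z^3$ proportional to $\varphi_\eps(z\sqrt{3/N})$. For cell $i$ of $\omega$ and cell $j$ of $\omega'$, define:
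\begin{itemize}
\item $X_{ij}$, the number of sites that receive more than $k$ visits from these two cells together;
\item $X^{ij}$, the number of sites that are overloaded when only visits at times belonging to the other cells are counted;
\item $Y_{ij}:=g\sum_{u,v}\rho(\omega_u-\omega'_v)$, where $u$ and $v$ range over the times of the two cells.
\end{itemize}
For fixed $\eps$, the variable $Y:=\sum_{i,j}Y_{ij}$ is bounded uniformly in $N$. Since $gN^2(3/N)^{3/2}\to\lambda$, it converges jointly with the paths to $\lambda I^\eps$.

Fix an integer $l\ge1$. Fix also a continuous function $F$, with $|F|\le1$, of the rescaled positions of the two paths at finitely many dyadic fractions of their durations, with times rounded down. For large $J$, it depends only on the displacements of the cells. Constants may now depend on $l$, but not on $J$ or $\eps$.

\begin{proposition}\label{prop:localize}
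We have $\EE X^2\le C$, and
\begin{align}
\Big|\,l\,\EE[F;X=l]-\sum_{i,j}\EE[FX_{ij};X^{ij}=l-1]\Big|&\le CJ^{-1/4}+o(1),\label{eq:locX}\\
\Big|\,\EE[FY;X=l-1]-\sum_{i,j}\EE[FY_{ij};X^{ij}=l-1]\Big|&\le CJ^{-1/20}+o(1).\label{eq:locY}
\end{align}
\end{proposition}

\begin{proposition}\label{prop:compare}
For every $\delta\in(0,1)$ there is $C_\delta$ such that, for all large $J$,
\[
\sum_{i,j}\big|\EE[F(X_{ij}-Y_{ij});X^{ij}=l-1]\big|\le C\sqrt\delta+C_\delta\big(\varpi_1(1/J)+\sqrt{\eps J}\big)+o(1).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:glue} for the lattice model, assuming Propositions~\ref{prop:localize} and \ref{prop:compare}]
Since $X$ is tight, we may pass to a subsequence along which it converges jointly with the rescaled paths. Combine the two propositions and let $N\to\infty$, $\eps\to0$, $J\to\infty$ and $\delta\to0$, in this order. In the limit,
\[
l\,\EE[F;X=l]=\lambda\,\EE[FI;X=l-1].
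\]
As $F$ is arbitrary, the conditional probabilities $\pi_l$ of $\{X=l\}$ given the limiting paths satisfy $l\pi_l=\lambda I\pi_{l-1}$ for all $l\ge1$. They sum to one, so $\pi_0=e^{-\lambda I}$.

Before the limit, the concatenation is admissible exactly when $X=0$, unless the junction itself is overloaded. The exception has probability at most $Cg$ by Lemma~\ref{lem:thick}(i). Since $(1-\eta(n,n'))Q_{n+n'}=w_{n+n'}\,Q_n\otimes Q_{n'}$, the theorem follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:localize}}

Write $G=G_{\lfloor TN\rfloor}$. By Lemma~\ref{lem:thick}(i) and \eqref{eq:bubble}, $\EE X\le C$.

Let $X^*$ be the number of overloaded sites visited by two different cells of the same path. For such a site and that path, either two successive visits are more than $k^4$ apart, or the first visit is within $k^5$ of a cutting time. By Lemma~\ref{lem:thick}(i),(ii) and \eqref{eq:bubble},
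\begin{equation}\label{eq:Xstar}
\EE X^*\le Ck^{-1}g\sqrt N+CgJk^5=o(1).
\end{equation}

Next we count pairs of distinct overloaded sites $x,y$. Together they receive at least $2k+2$ visits. By Lemma~\ref{lem:thick}(iv), the expected number of pairs with $|x-y|\le k^4$ is at most
\[
Ckr_2^{2k}\sum_{|x-y|\le k^4}(G(x)+G(y))^2\le Ck^{13}r_2^{2k}\sqrt N=o(1),
\]
because $r_2^2<r$. By Lemma~\ref{lem:thick}(iii), the expected number of pairs with $|x-y|>k^4$ whose first visits by $\omega$ are at most $m$ apart is at most
\[
Cg^2\sum_{x,y}G(x)\big(G(x)+G(y)\big)\,G_m(y-x)\,G(y-x)\le Cg^2\sqrt N\sqrt m\le C\sqrt{m/N}.
\]
The same holds with $\omega'$ in place of $\omega$. Taking $m=n$ gives $\EE X^2\le C$.

Let $\mathcal E$ be the event that $X^*=0$ and no cell visits two overloaded sites. Taking $m$ to be the largest cell length gives $\PP(\mathcal E^c)\le CJ^{-1/2}+o(1)$. On $\mathcal E$ we have $\sum_{i,j}X_{ij}=X$, and $X^{ij}=X-1$ whenever $X_{ij}\ge1$. Hence on $\mathcal E$,
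\[
\sum_{i,j}X_{ij}\one\{X^{ij}=l-1\}=l\,\one\{X=l\}.
\]
In general $\sum_{i,j}X_{ij}\le X+J^2X^*$. The Cauchy--Schwarz inequality and \eqref{eq:Xstar} now give \eqref{eq:locX}.

If $X^{ij}\ne X$, then cell $i$ of $\omega$ or cell $j$ of $\omega'$ visits an overloaded site. When $X^*=0$, at most $X$ cells of each path do so. Therefore
\[
\sum_{i,j}Y_{ij}\one\{X^{ij}\ne X\}\le2XY^*+Y\one\{X^*>0\},
\]
where $Y^*$ is the largest row or column sum of $(Y_{ij})$. The last term has mean $o(1)$. Each row or column sum is bounded, and converges to $\lambda$ times the mollified intersection local time of one limiting cell with the other path. By tameness, the fifth moment of this limit is at most a constant times the one for Brownian paths. Conditioning on the starting point of the cell and applying \eqref{eq:Ibound} bounds it by $CJ^{-5/4}$. Thus $\EE[(Y^*)^5]\le CJ^{-1/4}+o(1)$, and \eqref{eq:locY} follows from Cauchy--Schwarz. \qed

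\subsection{Multiplicities within one cell}

For a cell of length $m$, define kernels on $\Z^3\times\Z^3$ by
\begin{gather*}
U(x,y):=\sum_{u=0}^mp_u(x)p_{m-u}(y-x),\qquad U_0(x,y):=Q_m[\ell_x;\omega_m=y],\\
U_a(x,y):=\frac{Q_m(\ell_x=a,\ \omega_m=y)}{\gamma^2r^{a-1}}\quad(1\le a\le k).
\end{gather*}
The next lemma justifies the density $\gamma^2r^{a-1}$ used in \eqref{eq:gsum}, for all multiplicities up to $k$.

\begin{lemma}\label{lem:cell}
If $m/N\to\tau>0$ and $\tau$ is small, then
\[
\max_{0\le a\le k}\|U_a-U\|_1\le\big(\varpi_1(\tau)+o(1)\big)\,m .
\]
Moreover, $\|U(\cdot+z,\cdot)-U\|_1\le C|z|\sqrt m$ for all $z\in\Z^3$.
\end{lemma}

\begin{proof}
We use the standard estimate
\begin{equation}\label{eq:grad}
\|p_{u+1}(\cdot+e)-p_u\|_1\le C(1+u)^{-1/2}\qquad(|e|=1);
\end{equation}
see \cite[Chapter 2]{LL}. Pairing the term $u+1$ of $U(\cdot+e,\cdot)$ with the term $u$ of $U$ gives the last assertion. For $a=0$, cut at each time $u$ and apply \eqref{eq:dom}, Lemma~\ref{lem:cost} and \eqref{eq:lclt}.

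Let $a\ge1$. All errors below are uniform in $a$. Cut a path with $\ell_x=a$ at its first and last visits to $x$, reverse the first piece, and translate $x$ to the origin. We obtain a loop $\pi$ made of $a-1$ excursions, and two paths that never return to the origin. By Lemma~\ref{lem:thick}(ii), paths with an excursion longer than $k^4$ contribute $O(m/k)$ to $\|U_a\|_1$.

Let $\mathcal L$ be the set of loops with $a-1$ excursions, all of length at most $k^4$. Let $p(\pi)=6^{-|\pi|}$ be the free probability of $\pi$. Then $|\pi|\le k^5$ on $\mathcal L$, and
\[
\sum_{\pi\in\mathcal L}p(\pi)=(r-O(k^{-2}))^{a-1}=(1+o(1))\,r^{a-1}.
\]
The remaining part of $U_a(x,y)$ equals
\begin{equation}\label{eq:decomp}
\sum_{\pi\in\mathcal L}\frac{p(\pi)}{\gamma^2r^{a-1}}\sum_{u+v=m-|\pi|}\frac{Z_uZ_v}{Z_m}\,(Q_u\otimes Q_v)\big(\omega_u=-x,\ \omega'_v=y-x,\ \mathcal N\cap\mathcal A_\pi\big).
\end{equation}
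Here $\mathcal N$ is the event that neither path returns to the origin, and $\mathcal A_\pi$ is the event that the path reassembled with $\pi$ is admissible. By Lemma~\ref{lem:cost} and the bound $1-Z_{|\pi|}\le(k^5+1)r^k$, we have $Z_uZ_v/Z_m=1+O(\sqrt\tau)+o(1)$.

\smallskip\noindent\emph{Removing $\mathcal A_\pi$.}
Choose $\kappa\in(0,1)$ with $r_2^{2-\kappa}<r$. On $\mathcal N$ the origin receives exactly $a\le k$ visits. If $\mathcal A_\pi$ fails, then some $z\ne0$ satisfies one of the following:
\begin{enumerate}[label=(\arabic*)]
\item $\ell_z+\ell'_z>k$;
\item $|z|\le k^5$ and $\max(\ell_z,\ell'_z)\ge\kappa k/2$;
\item $|z|\le k^5$ and $\pi$ visits $z$ at least $(1-\kappa)k$ times.
\end{enumerate}
By Lemma~\ref{lem:thick}(i), case (1) has probability at most $Cg\sqrt m\le C\sqrt\tau$, and case (2) has probability at most $Ck^{15}r^{\kappa k/2}=o(1)$. In case (3) the loop returns at least $a-1+(1-\kappa)k$ times to $\{0,z\}$. No loop of $\mathcal L$ is an initial segment of another. Hence the total $p$-weight of these loops, divided by $r^{a-1}$, is at most
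\[
Ck^{15}(r_2/r)^{a-1}r_2^{(1-\kappa)k}\le Ck^{15}\big(r_2^{2-\kappa}/r\big)^k=o(1).
\]
So removing $\mathcal A_\pi$ and the factor $Z_uZ_v/Z_m$ changes \eqref{eq:decomp} by at most $(C\sqrt\tau+o(1))m$ in $\ell^1$.

\smallskip\noindent\emph{The escape factors.}
We claim that, uniformly in $\sqrt m\le u\le m$,
\[
\sum_x\big|Q_u(\omega_u=x,\ \text{no return to }0)-\gamma p_u(x)\big|\le\varpi_1(\tau)+o(1).
\]
A return after time $k$ has probability at most $K\sum_{k<v\le u}q_v(0)=o(1)$. By Lemma~\ref{lem:cost}, $Q_u$ is within $o(1)$ of $Q_k\otimes Q_{u-k}$, and hence of $P_k\otimes Q_{u-k}$. By \eqref{eq:lclt} we may replace $q_{u-k}$ by $p_{u-k}$. By \eqref{eq:grad}, $\|p_{u-k}(\cdot-z)-p_u\|_1=o(1)$ for every $z$ in the support of $p_k$. Finally, the $P_k$-probability of no return tends to $\gamma$. This proves the claim.

Terms with $u<\sqrt m$ or $v<\sqrt m$ contribute $O(\sqrt m)$. Thus, up to the permitted error, \eqref{eq:decomp} is an average over $\pi\in\mathcal L$ of
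\[
\sum_{u+v=m-|\pi|}p_u(x)p_v(y-x).
\]
Since $|\pi|$ is even and at most $k^5$, \eqref{eq:grad} shows that this kernel is within $Ck^5\sqrt m=o(m)$ of $U$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:compare}}

Consider first the pairs with $i\le\delta J$. The sum of their $X_{ij}$ is at most $J^2X^*$ plus the number of overloaded sites with $T_x\le\delta n$. By \eqref{eq:Xstar} and Lemma~\ref{lem:thick}(i), its mean is at most $C\sqrt\delta+o(1)$. The sum of their $Y_{ij}$ has mean at most $C\sqrt\delta$, by \eqref{eq:bubble} and the bound $Q_n(\omega_u=x)\le Kq_u(x)$. The pairs with $j\le\delta J$ are treated in the same way.

Now fix $i,j>\delta J\ge2$, and let $m,m'\asymp N/J$ be the lengths of the two cells. Write $\omega=\omega^-\circ\omega^i\circ\omega^+$, where $\omega^i$ is cell $i$. Let $\Pi$ be the product of the measures $Q$ of these three durations. Then $Q_n=b\,\chi\,\Pi$, where $\chi=w_n$ and $b\le K^2$ is a constant. Let $\bar\chi\ge\chi$ be the indicator that no site receives more than $k$ visits from $\omega^-$ and $\omega^+$ together. Define $\Pi',b',\chi',\bar\chi'$ in the same way from $\omega'$ and its cell $j$.

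Under $\Pi\otimes\Pi'$, the starting points of the two cells are independent of each other and of the steps of the cells. Each takes any given value with probability at most $C_\delta N^{-3/2}$. Note also that
\begin{equation}\label{eq:size}
N^{-3/2}\,g\,m\,m'\asymp J^{-2}.
\end{equation}

\smallskip\noindent\emph{Step 1: detaching the cells from their own paths.}
If $\chi\ne\bar\chi$, some site visited by $\omega^i$ receives more than $k$ visits from $\omega$. There are two possibilities. Either $\omega^i\circ\omega^+$ is not admissible, or it is admissible and visits within its first $m$ steps a site that is overloaded against $\omega^-$. Lemma~\ref{lem:cost} bounds the first possibility. For the second we use Lemma~\ref{lem:thick}(i), since the law of $\omega^i\circ\omega^+$ restricted to admissible paths is dominated by the corresponding $Q$. Hence
\begin{equation}\label{eq:chi}
\Pi(\chi\ne\bar\chi)\le Cg\sqrt m\le CJ^{-1/2}.
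\end{equation}

We need to weight this event by $X_{ij}+Y_{ij}$. Let $R_a$ and $R'_a$ be the numbers of sites visited exactly $a$ times by the two cells. Summed over all translations of cell $j$, the variable $X_{ij}$ gives $\sum_{a+a'>k}R_aR'_{a'}$, and $Y_{ij}$ gives $g(m+1)(m'+1)$. By Lemma~\ref{lem:thick}(i), $\sum_{a'>k-a}\Pi'[R'_{a'}]\le Cr^{k-a}m'$. With $R:=\sum_{a=1}^kr^{-a}R_a$, we obtain
\begin{equation}\label{eq:weighted}
(\Pi\otimes\Pi')[X_{ij}+Y_{ij};\chi\ne\bar\chi]\le C_\delta N^{-3/2}\,m'\;\Pi[r^kR+gm;\ \chi\ne\bar\chi].
\end{equation}
Write $R^2$ as a sum over pairs of sites visited by the cell. Pairs at distance more than $k^4$ contribute at most $Ck^2m^2$ to its mean, by Lemma~\ref{lem:thick}(iii). The other pairs, including the diagonal, contribute at most
\[
Ck^{12}\sum_xQ_m[r^{-2\ell_x};\ell_x\ge1]\le Ck^{12}r^{-k}m=o(m^2).
\]
Thus $\Pi[R^2]\le Ck^2m^2$ for large $N$. By Cauchy--Schwarz, \eqref{eq:chi} and \eqref{eq:size}, the right-hand side of \eqref{eq:weighted} is at most $C_\delta J^{-9/4}$. The same argument applies to $\chi'$. Therefore
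\begin{equation}\label{eq:detached}
\EE[F(X_{ij}-Y_{ij});X^{ij}=l-1]=bb'\,(\Pi\otimes\Pi')[\Phi\,(X_{ij}-Y_{ij})]+O(C_\delta J^{-9/4}),
\end{equation}
where $\Phi:=F\,\bar\chi\,\bar\chi'\,\one\{X^{ij}=l-1\}$.

\smallskip\noindent\emph{Step 2: integrating out the cells.}
The function $\Phi$ is bounded by one and depends on the two cells only through their displacements $y$ and $y'$. We can therefore integrate $X_{ij}-Y_{ij}$ over the cells with $y,y'$ and the four outer pieces held fixed. Let $z$ be the difference of the starting points of the cells, and let $U',U'_a$ be the kernels for length $m'$. The first term on the right of \eqref{eq:detached} is at most, in absolute value,
\[
C_\delta N^{-3/2}\sum_{x,z,y,y'}\Big|\sum_{a+a'>k}\gamma^4r^{a+a'-2}\,U_a(x,y)U'_{a'}(x+z,y')-g\,(\rho*U_0)(x,y)\,U'_0(x+z,y')\Big|,
\]
where $1\le a,a'\le k$ and the convolution acts on the first variable. This sum is the $\ell^1$ norm of a combination of tensor products.

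By Lemma~\ref{lem:cell}, every $U_a$ is within $(\varpi_1(1/J)+o(1))m$ of $U$, and likewise for the primed kernels. The same lemma gives $\|\rho*U-U\|_1\le C\sqrt{\eps Nm}\le Cm\sqrt{\eps J}$. Moreover $\|U\|_1=m+1$ and $\|U'\|_1=m'+1$. By \eqref{eq:gsum}, the coefficients $\gamma^4r^{a+a'-2}$ add up to $(1+o(1))g$, so the leading terms cancel. Using \eqref{eq:size}, the last display is at most
\[
C_\delta J^{-2}\big(\varpi_1(1/J)+\sqrt{\eps J}+o(1)\big).
\]
Summing this bound and the error in \eqref{eq:detached} over the at most $J^2$ pairs proves Proposition~\ref{prop:compare}. This completes the proof of Theorem~\ref{thm:glue}. \qed

\end{document}
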